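# The threshold width of every transitive permutation group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Friedgut and Kalai asked how the threshold width of a monotone property depends on its symmetry group. We determine the largest possible width, up to an absolute constant factor, for every transitive permutation group. It is attained, up to a constant, by one of two properties: containing a translate of a fixed set, or having a majority in some block of imprimitivity. The matching influence inequality holds at every bias and without monotonicity.

## 1. Introduction

Let $G$ be a transitive permutation group on a set $\Omega$ of size $n\ge2$. Give $\{0,1\}^\Omega$ the product measure of bias $p$. For $f:\{0,1\}^\Omega\to\{0,1\}$, let $I_p(f)$ be the expected number of pivotal coordinates. If $f$ is increasing and nonconstant, define $p_t$ by $\mathbb E_{p_t}f=t$. Put
$$W(G)=\max\{p_{2/3}-p_{1/3}: f\text{ increasing, nonconstant and }G\text{-invariant}\}.$$
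Logarithms are binary. The symbols $\lesssim,\gtrsim,\asymp$ and $C$ involve only absolute constants.

### Previous results

- Friedgut and Kalai [FK] proved $W(G)\lesssim1/\log n$ and raised the question of the dependence on $G$.
- Bourgain and Kalai [BK] proved $I_{1/2}(f)\ge c_\varepsilon\operatorname{Var}(f)\sup\{\varphi(t):\varphi(t)>t^{1+\varepsilon}\}$, where $\varphi(t)$ is the least logarithm of the orbit size of a $t$-set. For graph properties on $m$ vertices this gives $(\log m)^{2-\varepsilon}$.
- Kelman, Kindler, Lifshitz, Minzer and Safra [KKLMS] refined this method. They obtain $I_{1/2}(f)\gtrsim K\operatorname{Var}(f)$ when every set $S$ with $|S|\le K$ has orbit size at least $K^{C|S|}$. For graphs this gives $(\log m/\log\log m)^2$.
- In 2026, OpenAI [O1, O2] obtained the sharp order $(\log m)^{r/(r-1)}$, at every bias, for graphs and for $r$-uniform hypergraphs with $r$ fixed.

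The general bounds lose unbounded factors, and the last result concerns one family of actions. We give the sharp order for all transitive groups.

### The result

For nonempty $U\subseteq\Omega$, let $U^G$ be its orbit and put $\kappa(U)=|U|\cdot|U^G|^{1/|U|}$. Define
$$\kappa(G)=\min_U\kappa(U),\qquad \beta(G)=\min_B\sqrt{|B|\log(2n/|B|)},\qquad \theta(G)=\min\{\kappa(G),\beta(G)\}.$$
Here $B$ ranges over the blocks of $G$ with $|B|\ge\log n$, including $\Omega$.

**Theorem.** Let $G$ be transitive.

1. For every $G$-invariant $f:\{0,1\}^\Omega\to\{0,1\}$ and every $0<p<1$,
$$I_p(f)\gtrsim\theta(G)\operatorname{Var}_p(f).$$
2. $W(G)\asymp1/\theta(G)$.

Part 2 shows that $\theta(G)$ is the best constant in part 1, up to an absolute factor, that works for all $p$ simultaneously.

Section 8 evaluates $\theta$ in two cases. For $r$-uniform hypergraphs, $\theta\asymp r(\log(m/r))^{r/(r-1)}$ uniformly in $2\le r\le m/2$. This recovers [O1, O2] with the sharp dependence on $r$. The second example has $\theta\asymp\log n\,\log\log\log n$.

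### Method and credit

We start from the strategy of Ada, Fawzi and Hatami [AFH] for the spectral norm of symmetric functions. Symmetry spreads Fourier weight evenly over orbits. Derivatives of a symmetric function are noise sensitive, a fact originating in [OWZ], so their weight cannot stay on low levels.

We apply the first principle to a random *subset* of a set $S$ drawn from the spectrum. The stabilizer of that subset has small index, and it has short orbits on almost all of $S$. Those orbits yield a set $U$ with $\kappa(U)$ small, unless $G$ has a large alternating chief factor. Such a factor divides the coordinates into "rows", and we then prove the second principle for rows (Lemmas 7 and 8).

Lemmas 1 and 2 are variants of the inductive method of [BK, KKLMS]. The restriction to a random set of rows is related to the restriction to a vertex block in [O1, O2]. The supports in Section 5 follow Babai's treatment of alternating quotients [B]. The quoted group theory depends on the classification of finite simple groups.

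## 2. Notation and quoted results

In proving part 1 we may assume that $p\le1/2$ and that $f$ is nonconstant. Let $\chi_S$ be the orthonormal $p$-biased characters. The *weight* of a family of sets is the sum of $\hat f(S)^2$ over that family. For a function $F$ put
$$\mathcal E_B(F)=\sum_S|S\cap B|\hat F(S)^2,\qquad \mathcal E(F)=\sum_S|S|\hat F(S)^2.$$
We write
$$V=\operatorname{Var}_p(f),\quad \mathcal E=\mathcal E(f)=p(1-p)I_p(f),\quad d=\mathcal E/V\ge1,\quad H=9/p,\quad \lambda=\log(1/p)+6.$$
It suffices to prove
$$\theta(G)\lesssim d/p.\tag{1}$$
Since $\theta(G)\le\sqrt n$, we may assume $n$ is large.

Let $E_B$ average over the coordinates in $B$, and put $F^B=\mathbb E[F\mid x_B]-\mathbb EF$. For Boolean $F$,
$$\|F^B\|_1\le\|F-E_BF\|_1=2\|F-E_BF\|_2^2\le2\mathcal E_B(F).\tag{2}$$

For $K\le G$ put $\iota(K)=\log[G:K]$. For $X\subseteq\Omega$, let $G_{(X)}$ be its pointwise stabilizer and put $\iota(X)=\iota(G_{(X)})$. Then $\iota(X\cup X')\le\iota(X)+\iota(X')$.

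We use the following results.

**(F1)** [OD, Theorem 10.21]. If $g$ has degree at most $\ell$, then $\|g\|_4^4\le H^\ell\|g\|_2^4$.

**(F2)** [KLLM, Theorem 1.3]. If $\sum_{S\supseteq T}\hat g(S)^2\le\xi\,(p(1-p))^{|T|}\|g\|_2^2$ for all $T$, then $\|\sum_S5^{-|S|}\hat g(S)\chi_S\|_4\le\xi^{1/4}\|g\|_2$.

**(G1)** [M, Theorem 1.1]. A primitive group $P$ of degree $m$ contains $A_m$, or satisfies $\log|P|\lesssim\log^2m$, or lies in $S_a\wr S_b$ acting on $\binom{[a]}c^b$ with $c\le a/2$ and $bc\ge2$.

**(G2)** [DM, Theorem 5.2A]. Let $|D|=v\ge1000$, and let $P\le\operatorname{Alt}(D)$ have index at most $2^{v/1000}$. There is a unique $\Delta\subset D$ with $|\Delta|<v/4$ such that $P$ preserves $\Delta$ and contains $\operatorname{Alt}(D\setminus\Delta)$.

**(G3)** [B, Lemma 8.3.1]. If a transitive group of degree $m$ maps onto $A_v$, with $v>\max\{8,2+\log m\}$, then its point stabilizers do not map onto $A_v$ under that map.

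**(G4)** There is a constant $C_1\ge1000$ with the following property. If a finite simple group that is not alternating has a section $A_v$, with $v\ge C_1$, then all its proper subgroups have index greater than $2^{v/C_1}$.

For (G4), note that for large $v$ such a group is classical of dimension $\gtrsim v$, by [DM, Theorem 5.7A]. Its minimal permutation degree is at least exponential in that dimension [KL, Table 5.2.A].

## 3. Part 2 follows from part 1

For increasing $f$ write $P(p)=\mathbb E_pf$. Russo's formula $P'=I_p(f)$ and part 1 give $W(G)\lesssim1/\theta(G)$. Two constructions give the converse. The first is the tribes construction used in [FK, BK].

Let $f$ indicate that the input contains a member of $U^G$. Then $P(p)\le|U^G|p^{|U|}$ and $pP'(p)\le|U|P(p)$. Hence $p_{1/3}\ge(3|U^G|)^{-1/|U|}$ and $p_{2/3}\ge2^{1/|U|}p_{1/3}$. The width is therefore $\gtrsim1/\kappa(U)$.

Now let $B$ be a block of size $b\ge\log n$, and put $t=n/b$. If $b\le C\log(2t)$, then $\kappa(B)\le2b\lesssim\sqrt{b\log(2t)}$, and the first construction suffices.

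Otherwise let $f$ indicate that some translate of $B$ contains at least $b/2$ ones. Then $P=1-(1-\alpha)^t$, where $\alpha(p)=\Pr[\operatorname{Bin}(b,p)\ge b/2]$. On $[p_{1/3},p_{2/3}]$ we have $t\alpha\asymp1$ and, by Hoeffding's inequality, $1/4\le p\le3/4$. The subgaussian binomial tail gives $\alpha'\lesssim\alpha\sqrt{b\log(2/\alpha)}$ there. Thus $P'\le t\alpha'\lesssim\sqrt{b\log(2t)}$, as required.

## 4. Small subsets of a spectral set

Let $0<\delta\le1/2$. Call $\tau\in(0,1]$ *$(m,\delta)$-admissible* if every Boolean $F$, on any number of variables, satisfies
$$\sum_{1\le|T|\le m,\ |\hat F(T)|<\tau}\hat F(T)^2\le\delta\,\mathcal E(F).$$

**Lemma 1.** Let $\tau$ be $(m,\delta)$-admissible, $F$ Boolean, $A$ a set of coordinates, and $\ell\ge1$. For $T\subseteq A$ put
$$b_T=\sum_{S\cap A=T,\ |S|\le\ell}\hat F(S)\chi_{S\setminus A}.$$
Call $T$ *light* if $1\le|T|\le m$ and $\|b_T\|_2^2\le\gamma:=\delta^4\tau^2H^{-\ell}$. Then $w:=\sum_{T\text{ light}}\|b_T\|_2^2\le3\delta\,\mathcal E(F)$.

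*Proof.* For an assignment $y$ outside $A$, let $F_y$ be the restriction and put $a_T(y)=\widehat{F_y}(T)$. Then $w=\sum_{T\text{ light}}\mathbb E[a_Tb_T]$.

By admissibility and Cauchy–Schwarz, the terms with $|a_T|<\tau$ contribute at most $\sqrt{w\delta\mathcal E(F)}$. By Hölder's inequality and (F1), the others contribute at most
$$\Big(\tau^{-2/3}\sum_{T\ne\emptyset}\mathbb Ea_T^2\Big)^{3/4}\Big(H^\ell\gamma\sum_{T\ne\emptyset}\|b_T\|_2^2\Big)^{1/4}\le\delta\operatorname{Var}F\le\delta\mathcal E(F).$$
Solving $w\le\sqrt{w\delta\mathcal E(F)}+\delta\mathcal E(F)$ proves the lemma. ∎

**Lemma 2.** There is an $(m,\delta)$-admissible $\tau(m,\delta)$ with
$$\log(1/\tau(m,\delta))\lesssim m\log(2m)\log\frac{2m}{p\delta}.$$

*Proof.* We may assume $m$ is a power of two. Since $|\hat F(\{i\})|\le\mathcal E_{\{i\}}(F)/p$, we can take $\tau(1,\delta)=p\delta$. For the inductive step put
$$\eta=\delta/(27m),\qquad\gamma=\eta^4\tau(m,\eta)^2H^{-2m},\qquad\tau(2m,\delta)=\eta\gamma.$$
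Consider the sets $S$ with $1\le|S|\le2m$ and $|\hat F(S)|<\eta\gamma$. A uniformly random $A$ splits each of them into two parts of size at most $m$ with probability at least $1/(2m+1)$. Fix $A$ that does so for at least this fraction of their weight.

Apply Lemma 1 to $A$ and to its complement, with $\ell=2m$ and error $\eta$. The split sets having a light part have weight at most $6\eta\mathcal E(F)$. The remaining split sets number at most
$$(1+\operatorname{Var}F/\gamma)^2-1\le3\operatorname{Var}F/\gamma^2,$$
so they have weight at most $3\eta\mathcal E(F)$. The total weight is at most $9(2m+1)\eta\mathcal E(F)\le\delta\mathcal E(F)$.

When the recursion is unrolled from $m=2^j$, every error parameter is at least $\delta_0=\delta(27m)^{-j}$. This gives $\log(1/\tau)\le m\big(6\log(1/\delta_0)+(j+1)\log H\big)$. ∎

We return to the invariant function $f$. The levels $1\le|S|\le2d$ have weight at least $V/2$. Hence there is a power of two $k\le4d$ such that
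$$\sum_{k/2<|S|\le k}\hat f(S)^2\ge\frac{kV}{16d}.\tag{3}$$
Fix this $k$. Let $\mathcal S$ be a random set with $k/2<|\mathcal S|\le k$, drawn with probability proportional to $\hat f(S)^2$.

**Lemma 3.** Let $A\subseteq\Omega$ be random and independent of $\mathcal S$. The probability that $1\le|\mathcal S\cap A|\le m$ and
$$\iota(\mathcal S\cap A)>(\lambda-1)|\mathcal S|+Cm\log(2m)\log\frac{2m}{p\delta}$$
is at most $48d^2\delta$.

*Proof.* Fix $A$ and $\ell\le k$. For $T\subseteq A$ with $|T|\le m$, invariance gives
$$\|b_T\|_2^2\le\sum_{S\supseteq T,\ |S|\le\ell}\hat f(S)^2\le\frac{2^\ell}{|T^G|}\le2^\ell m!\,2^{-\iota(T)}.$$
Note that $\log(2H)\le\lambda-1$. By Lemma 2, if $|S|=\ell$ and the event in the statement holds, then $S\cap A$ is light. By Lemma 1 such sets have weight at most $3\delta\mathcal E$. Sum over $\ell$ and divide by (3). ∎

Take $m=1$ and $\delta=1/(500d^2)$, and put each point in $A$ independently with probability $1/k$. Then $|\mathcal S\cap A|=1$ with probability at least $1/(2e)$. A single point has $\iota=\log n$, so
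$$\log n\le(\lambda-1)k+C\log(2d/p)\lesssim\lambda d.\tag{4}$$

## 5. Large alternating factors

### Supports and rows

A *large factor* is a chief factor $M/N\cong A_v^t$ of $G$ with $v\ge C_1\log n$. Fix one. Let $D_1,\dots,D_t$ be the natural domains of its simple factors, identified with their subgroups of index $v$. By conjugation, $G$ acts transitively on $\mathcal D=D_1\sqcup\dots\sqcup D_t$ and permutes the domains. The group $M$ induces $\prod_i\operatorname{Alt}(D_i)$.

Suppose $\iota(K)\le v/C_1$. The image $\bar K$ of $K\cap M$ in $M/N$ has index at most $2^{\iota(K)}$. Apply (G2) to each $\bar K\cap\operatorname{Alt}(D_i)$, obtaining sets $\Delta_i$. These intersections are normal in $\bar K$, so
$$\prod_i\operatorname{Alt}(D_i\setminus\Delta_i)\le\bar K\le\prod_i\operatorname{Alt}(D_i)_{\{\Delta_i\}}.\tag{5}$$
Define the *support* $\operatorname{sp}(K)=\bigcup_i\Delta_i$. Supports are equivariant under conjugation, and they can only grow on passing to a subgroup. By (5), $\prod_i\binom v{|\Delta_i|}\le2^{\iota(K)}$. Hence
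$$|\operatorname{sp}(K)|\le h/\log(v/h)\qquad\text{whenever }\iota(K)\le h\le v/C_1.\tag{6}$$
Write $\operatorname{sp}(\omega)=\operatorname{sp}(G_\omega)$, a set of size at most $\log n$. For $T\subseteq\Omega$ put $\operatorname{sp}(T)=\bigcup_{\omega\in T}\operatorname{sp}(\omega)$.

Let $Y$ be a subset of one domain with $|Y|\ge v/4$, and let $P$ be the preimage of $\operatorname{Alt}(Y)$ in $M$. If two normal subgroups of $P$ map onto $\operatorname{Alt}(Y)$, so does their commutator, and hence their intersection. Let $L(Y)$ be the smallest such normal subgroup. It fixes $\mathcal D\setminus Y$ pointwise, and $L(Y)^\pi=L(Y^\pi)$ for $\pi\in G$. Moreover,
$$Y\cap\operatorname{sp}(K)=\emptyset\quad\Longrightarrow\quad L(Y)\le K.\tag{7}$$
Indeed, $K\cap P$ maps onto $\operatorname{Alt}(Y)$ and has index at most $2^{v/C_1}$ in $P$. By (G3), applied to the coset action, its core in $P$ has nontrivial image. The core therefore maps onto $\operatorname{Alt}(Y)$ and contains $L(Y)$.

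A *half-set* is a subset of one domain of size $\lfloor v/2\rfloor$. Let $T\subseteq\Omega$ with $|\operatorname{sp}(T)|\le v/10$. Let $b\in\operatorname{sp}(T)$ and $a\notin\operatorname{sp}(T)$ lie in the same domain $D$. Choose a half-set $Y\ni a$ with $Y\cap\operatorname{sp}(T)=\{b\}$. A *shift of $T$ from $b$ to $a$* is the restriction to $T$ of some $\pi\in L(Y)$ with $b^\pi=a$.

**Lemma 4.** The set of shifts does not depend on $Y$.

*Proof.* Let $Y'$ be another choice. Take $\sigma\in L(D\setminus(\operatorname{sp}(T)\cup\{a\}))$ with $Y^\sigma=Y'$. The support of $T^\pi$ is that of $T$ with $b$ replaced by $a$. By (7), $\sigma$ fixes $T$ and $T^\pi$ pointwise. So $\sigma^{-1}\pi\sigma\in L(Y')$ agrees with $\pi$ on $T$ and sends $b$ to $a$. ∎

For $b\in\operatorname{sp}(\omega)$, let $\phi(\omega,b)$ be the number of images of $\omega$ under shifts from $b$ to $a$. Conjugation by $L(D\setminus\operatorname{sp}(\omega))$ shows that this does not depend on $a$. The function $\phi$ is $G$-invariant. Define the *row* of $b$ by
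$$R_b=\{\omega:\ b\in\operatorname{sp}(\omega),\ \phi(\omega,b)\le\log v\}.$$
All rows have the same size $r$. Call the factor *narrow* if $1\le r\le\log v$, and *wide* if $r>\log v$. In both cases $v\le n$, by (5).

We will use the following observation.

**(∗)** If $\omega\in R_b$ and $a\in\operatorname{sp}(\omega)\setminus\{b\}$, then all images of $\omega$ under shifts from $a$ lie in $R_b$. There are between $v/2$ and $v\phi(\omega,a)$ such images.

This holds because the group elements involved fix $b$, and different targets give different supports.

### Two constructions of sets with small orbits

**Lemma 5.** Let $\emptyset\ne Z\subseteq R_b$, with $\iota(Z)\le h$ and $|Z|\ge\frac12\log(v/h)$. Then $\kappa(G)\lesssim h+\log^2v$.

*Proof.* Put $h_1=\min\{h+\log^2v,\,v/4\}$ and shrink $Z$ to size $\lceil\frac12\log(v/h_1)\rceil$. If $h_1=v/4$, this leaves one point. In either case $\iota(Z)$, $\log n$ and $\log^2v$ are at most $h_1$, and
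$$|\operatorname{sp}(Z)|\le\log n\,\log(v/\log n)\le v/10.$$

Let $D$ be the domain of $b$. For $a\in D\setminus\operatorname{sp}(Z)$, let $Z_a$ be the union of the images of $Z$ under all shifts from $b$ to $a$. These sets are disjoint, as their supports show. They are permuted transitively by $L(D\setminus\operatorname{sp}(Z))$, so they have a common size $w$. We have $|Z|\le w\le|Z|\log v\le h_1$.

Let $U$ be a union of $j=\lceil h_1/w\rceil$ of them, so $h_1\le|U|\le2h_1$. It is determined equivariantly by $Z$, $b$ and a $j$-subset of $D$. Since $\log(ev/j)\le\log(ew)+\log(v/h_1)\le4w$,
$$\log|U^G|\le\iota(Z)+\log|\operatorname{sp}(Z)|+j\log(ev/j)\le6|U|.$$
Thus $\kappa(U)\lesssim h_1$. ∎

**Lemma 6.** Let $\ell$ be a sufficiently large integer, $\mu\ge1$, and $2\mu\ell\ge\log n$. Suppose $\iota(K)\le\mu\ell$ and $K$ has an orbit $O$ with $\ell\le|O|\le2^{\ell^{0.1}}$. Then either $\kappa(G)\lesssim\ell2^\mu$, or $G$ has a narrow or wide factor with $4C_1\mu\ell\le v\le2|O|$.

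*Proof.* In a maximal chain of $K$-blocks in $O$, choose consecutive blocks $B'\subset B$ with $s:=|B'|<\ell\le|B|$. The stabilizer $K_1$ of $B$ in $K$ has $\iota(K_1)\le(\mu+1)\ell$. It acts primitively on the $m=|B|/s$ translates of $B'$ in $B$, which we call cells.

Put $j=\lceil\ell/s\rceil$. If some set of $j$ cells has $K_1$-orbit of size at most $2^{8\ell}$, its union $U$ has $\ell\le|U|\le2\ell$ and $\kappa(U)\le2\ell\,2^{\mu+9}$. We are then done.

Such a set exists in the second case of (G1), since the induced group is small. It also exists in the third case. There $b,c,\log a\le\ell^{0.1}$. Fix $y=\min\{a,2c+2\lceil\sqrt j\rceil\}$ elements in each of the $b$ copies of $[a]$. The resulting subgroup has index $2^{O(\ell^{0.7})}$ and fixes $\binom yc^b\ge j$ cells.

We may therefore assume that $K_1$ induces at least $A_m$ and that $\binom mj>2^{8\ell}$. This implies $\log(em/j)>4s$, hence $m\ge4^s\ell$. If $m<4C_1\mu\ell$, then $4\ell\le|B|\lesssim\mu^2\ell$, and
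$$\kappa(B)\lesssim\mu^2\ell\,2^{(\mu+1)/4}\lesssim\ell2^\mu.$$
So assume $m\ge4C_1\mu\ell$. Then $\iota(K_1)\le m/C_1$.

In a chief series of $G$, let $M$ be the lowest term for which $K_1\cap M$ moves a cell, and let $N$ be the preceding term. Being normal in $K_1$, the group $K_1\cap M$ induces at least $A_m$. This action factors through its image $\bar K_1$ in $M/N\cong T^t$, where $T$ is simple. Thus $A_m$ is a section of $T$.

If $T$ were not alternating, (G4) would give $\bar K_1=T^t$, which has no composition factor $A_m$. Hence $T=A_v$ with $v\ge m$, and the factor is large.

Apply (5) to $K_1$. The quotient of $\bar K_1$ by the left side embeds in $\prod_i\operatorname{Sym}(\Delta_i)$, where $|\Delta_i|<m$. So for some $Y=D_i\setminus\Delta_i$, the simple normal subgroup $\operatorname{Alt}(Y)$ moves a cell. It must induce $A_m$. Consequently $|Y|=m$, $v\le2m$, and the cells can be labelled equivariantly by $Y$.

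Take $\omega$ in the cell labelled $b$. By (7), $L(Y)\le K_1$. The stabilizer of $\omega$ in $L(Y)$ has index at most $s<m-1$ in the stabilizer of $b$, so it induces all of $\operatorname{Alt}(Y\setminus\{b\})$. Hence $\operatorname{sp}(\omega)\cap Y\subseteq\{b\}$. Equality holds by (7), since $L(Y)$ moves $\omega$.

Using a half-set inside $Y$, we see that every shift from $b$ to $a\in Y\setminus\{b\}$ takes $\omega$ into cell $a$. Thus $\phi(\omega,b)\le s\le\log v$, and $R_b\ne\emptyset$. ∎

## 6. Proof of (1) when there is a narrow factor

By (∗), every $\omega\in R_b$ has support $\{b\}$. By transitivity the rows partition $\Omega$, and the sets $B_i=\bigcup_{b\in D_i}R_b$ are blocks. By (7), $L(Y)$ fixes every point outside the rows indexed by $Y$.

Given distinct $a,b,c$ in one domain, choose half-sets $Y\ni a,b$ and $Y'\ni b,c$ with $Y\cap Y'=\{b\}$. Take $\pi\in L(Y)$ and $\sigma\in L(Y')$ with $b^\pi=a$ and $b^\sigma=c$. As in Bochert's classical argument, $\pi^{-1}\sigma^{-1}\pi\sigma$ permutes these three rows cyclically and fixes all other points.

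Let $n_i(S)$ be the number of rows of $B_i$ that meet $S$. The next lemma is the noise sensitivity principle of [OWZ, AFH], for rows.

**Lemma 7.** For every real $s\ge1$,
$$\sum_S\hat f(S)^2\sum_i\min\{n_i(S),s\}\lesssim\sqrt{s/(vp^r)}\;\mathcal E.$$

*Proof.* We first show that
$$\sum_{S:\,n_i(S)\le s}n_i(S)\hat f(S)^2\lesssim\sqrt{s/(vp^r)}\;\mathcal E_{B_i}(f).\tag{8}$$
This is trivial for $s>v/12$. Otherwise take $J\subseteq D_i$ of size $j=\lfloor v/(2s)\rfloor$. Fix all variables outside the rows of $J$, obtaining a function $F$.

By the three-cycles above, the orthogonal functions $F^{R_b}$, $b\in J$, have equal $L^2$ norms. These norms are therefore at most $j^{-1/2}$, and so $\|F^{R_b}\|_\infty\le(jp^r)^{-1/2}$. By (2),
$$\sum_{b\in J}\|F^{R_b}\|_2^2\le2(jp^r)^{-1/2}\mathcal E(F).$$
Averaged over the fixed variables, the left side is the weight of the sets meeting exactly one row of $J$.

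Now choose $J$ uniformly. A set with $n_i(S)\le s$ meets exactly one row of $J$ with probability at least $n_i(S)j/(2v)$. The mean of $\mathcal E(F)$ is $(j/v)\mathcal E_{B_i}(f)$. This proves (8).

Finally apply (8) at the scales $2^as$, using $\min\{x,s\}\le\sum_{a\ge0}2^{1-a}x\,\mathbf 1[x\le2^as]$. ∎

Put $\ell=\max\{\log(2t),r\}$ and $z=p(v/\ell)^{1/r}$, so that $vp^r=\ell z^r$. A union $U$ of $\lceil\ell/r\rceil$ rows in one block has $\kappa(U)\lesssim\ell z/p$. If $r=1$, we also have $\beta(G)\le\sqrt{v\ell}\le\ell\sqrt z/p$. It therefore suffices to prove
$$d\gtrsim\ell z\quad(r\ge2),\qquad d\gtrsim\ell\min\{z,\sqrt z\}\quad(r=1).\tag{9}$$

**Case 1: $r>\log(2t)$.** Here $\ell=r\ge2$. If $z\ge2$, Lemma 7 with $s=1$ gives $d\gtrsim z^{r/2}\gtrsim rz$. If $z<2$, then $\lambda\lesssim\log(4/z)(\log v)/r$, because $r\le\log v$. So (4) gives $d\gtrsim r/\log(4/z)\gtrsim rz$.

**Case 2: $\ell=\log(2t)$.** Define
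$$d^*=V^{-1}\sum_S\hat f(S)^2\sum_i\min\{|S\cap B_i|,\ell\}.$$
Then $1\le d^*\le d$, and Lemma 7 gives $d^*\lesssim rz^{-r/2}d$. We claim that
$$d^*\gtrsim\ell\min\{1,z\}.\tag{10}$$
This implies (9): use the first upper bound on $d^*$ when $z\le2$, and the second when $z>2$.

To prove (10), we may assume $2d^*<\ell$. Put $s=\lfloor2d^*\rfloor$. By Markov's inequality, the levels $1\le|S|\le s$ have weight at least $V/2$. Let $\psi=f-E_{B_1}f$, and let $g$ be its part of degree at most $s$. Transitivity on the blocks gives
$$\|g\|_2^2\ge V/(2t),\qquad\|\psi\|_2^2\le d^*V/t.$$

The function $\sum_S5^{|S|}\hat g(S)\chi_S$ is $M$-invariant. A set $T$ meets at least $|T|/r$ rows. So a random $M$-translate of a set of size at most $s$ contains $T$ with probability at most $(s/v)^{|T|/r}\le(p/z)^{|T|}$.

Thus (F2) gives $\|g\|_4\le Q^s\|g\|_2$, where $Q=5\max\{1,2/z\}$. By Hölder's inequality and (2),
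$$\frac V{2t}\le\|g\|_2^2\le Q^{2s}\|\psi\|_{4/3}^2\le Q^{2s}(2d^*V/t)^{3/2}.$$
Hence $t\le32(d^*)^3Q^{4s}$, and so $\ell\lesssim d^*\log Q$. This proves (10).

## 7. Proof of (1) when there is no narrow factor

We prove $\kappa(G)\lesssim d/p$.

First apply Lemma 6 with $K=G$, $\mu=1$ and $\ell=\lceil\log^{10}n\rceil$. If it produces a wide factor, apply Lemma 5 to $\lceil\log v\rceil$ points of a row. Either way, $\kappa(G)\lesssim\log^{10}n$. We may therefore assume $d/p\lesssim\log^{10}n$.

Put $h=\lambda k$. By (4),
$$k\gtrsim\log n/\log\log n,\qquad\log n\le h,\qquad d\le k^{11},\qquad\lambda\lesssim\log k.$$
Since $k\le4d$ and $\lambda^2\lesssim1/p$, **either of the bounds $\kappa(G)\lesssim k/p$ or $\kappa(G)\lesssim\lambda h$ finishes the proof.** Below, "with high probability" means with probability $1-o(1)$ as $k\to\infty$, uniformly in all other data.

### Step 1: short orbits

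Let $A$ be the union of $\lceil k^{0.94}\rceil$ independent random sets, each containing every point independently with probability $k^{-0.97}$. Put $X=\mathcal S\cap A$. Call a point of $\mathcal S$ *exceptional* if its $G_{(X)}$-orbit has size greater than $2^{k^{0.09}}$. With high probability:

**(a)** $\iota(X)\le\lambda|\mathcal S|\le h$.

**(b)** There are fewer than $k^{0.97}$ exceptional points.

For (a), note that $|X|\le2k^{0.97}$ with high probability, and apply Lemma 3 with $\delta=k^{-30}$.

For (b), reveal the random sets one at a time. While at least $k^{0.97}$ points are exceptional for the current $X$, the next set contains one with probability at least $1-1/e$. Each such success raises $\iota(X)$ by more than $k^{0.09}$. Orbits only shrink. So, outside an event of probability $o(1)$, failure of (b) forces $\iota(X)\ge k^{1.03}/2$, contrary to (a).

Take an outcome satisfying (a) and (b), and put $\ell=|\mathcal S|$. Suppose every nonexceptional point has $G_{(X)}$-orbit of size less than $\ell$. Then some union $U$ of these orbits satisfies $\ell-k^{0.97}\le|U|\le2\ell$. Since $\log|U^G|\le\lambda\ell$ and $\lambda k^{-0.03}=o(1)$, we get $\kappa(U)\lesssim k2^\lambda\lesssim k/p$, and we are done.

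Otherwise apply Lemma 6 with $K=G_{(X)}$ and $\mu=\lambda$. We are done unless there is a wide factor with
$$2C_1h\le v\le2^{k^{0.09}+1}.$$
Fix this factor and put $\rho=\log(v/h)$. From now on $\mathcal S$ and $A$ are random again.

### Step 2: each point lies in one row

Let $\omega\in R_b$ and $a\in\operatorname{sp}(\omega)\setminus\{b\}$. Suppose $\log\phi(\omega,a)\le k^{0.8}$. The subset of $R_b$ described in (∗) is invariant under $G_\omega\cap G_a$, and $\iota(G_\omega\cap G_a)\le2h$. Any $\lceil\log v\rceil$ of its points therefore form a set $Z$ with
$$\iota(Z)\le2h+\lceil\log v\rceil(\log v+k^{0.8})\le3h.$$
Lemma 5 then finishes the proof. So we may assume
$$\log\phi(\omega,a)>k^{0.8}\qquad\text{for all }\omega\in R_b,\ a\in\operatorname{sp}(\omega)\setminus\{b\}.\tag{11}$$
In particular the rows partition $\Omega$, and $G_b$ is transitive on $R_b$.

For $\omega\in R_b$ define the *rigid support* $\operatorname{rig}(\omega)=\operatorname{sp}(\omega)\setminus\{b\}$. Extend this notation to sets by taking unions.

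### Step 3: the rigid support is small

We show that with high probability:

**(c)** $|\operatorname{rig}(\mathcal S)|\le2h/(\rho-1)$.

Trivially $|\operatorname{rig}(\mathcal S)|\le k^3$. Call one of its elements *popular* if it belongs to $\operatorname{rig}(\omega)$ for at least $k^{0.1}$ points $\omega\in\mathcal S$. The set $A$ has density at least $k^{-0.03}/2$. By a union bound, with high probability all popular elements lie in $\operatorname{sp}(X)$.

For $J\subseteq\mathcal D$ put $A(J)=\{\omega:\operatorname{rig}(\omega)\cap J\ne\emptyset\}$. We claim that, with high probability,
$$\iota(\mathcal S\cap A(J_0))\le h\tag{12}$$
for every set $J_0$ of at most $k^{0.3}$ unpopular elements of $\operatorname{rig}(\mathcal S)$.

These intersections have size at most $k^{0.4}$. Let $J$ contain each element of $\mathcal D$ independently with probability $k^{-3}$. Given $\mathcal S$ and a violating $J_0$, we have $J\cap\operatorname{rig}(\mathcal S)=J_0$ with probability at least $k^{-3k^{0.3}}/4$. Apply Lemma 3 to $A(J)$, with $m=\lfloor k^{0.4}\rfloor$ and $\delta=2^{-k^{0.4}}$. It bounds the probability that a violating $J_0$ exists by
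$$192\,d^2\,2^{-k^{0.4}}k^{3k^{0.3}}=o(1).$$

Now build $J_0$ greedily from the empty set, writing $T=\mathcal S\cap A(J_0)$. If an unpopular $a\in\operatorname{rig}(\omega)$, with $\omega\in\mathcal S$, lies outside $\operatorname{sp}(G_{(T)})$, add $a$ to $J_0$.

Before this addition, there is a half-set avoiding $\operatorname{sp}(G_{(T)})$ and meeting $\operatorname{sp}(\omega)$ exactly in $a$. By (7), the $G_{(T)}$-orbit of $\omega$ has size at least $\phi(\omega,a)$. By (11), the addition raises $\iota(T)$ by more than $k^{0.8}$.

By (12), the process stops within $h/k^{0.8}<k^{0.3}-1$ steps. At that point $\operatorname{rig}(\mathcal S)\subseteq\operatorname{sp}(G_{(X\cup T)})$ and $\iota(X\cup T)\le2h$. Now (6) gives (c).

### Step 4: sparsely occupied rows carry little weight

Let $u\ge1$ be an integer. Call a pair $(S,b)$ *sparse* if
$$|\operatorname{sp}(S)|\le3h,\qquad1\le|S\cap R_b|\le2u,\qquad b\notin\operatorname{rig}(S).$$

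**Lemma 8.** With $j=\lfloor v/(12h)\rfloor$,
$$\sum_{(S,b)\text{ sparse}}\hat f(S)^2\le4H^uj^{-1/3}\mathcal E.$$

*Proof.* Fix a $j$-subset $J$ of a domain, and put $R_J=\bigcup_{b\in J}R_b$. For $b\in J$, let $g_b$ be the sum of $\hat f(S)\chi_S$ over all $S$ such that $(S,b)$ is sparse and $\operatorname{sp}(S)\cap J=\{b\}$. Put $g=\sum_bg_b$. A subscript $y$ denotes restriction by an assignment outside $R_J$.

We claim that $\|g_{b,y}\|_2$ does not depend on $b$. The sets occurring in $g_b$ are exactly the unions $T\cup S'$ such that

- $T\subseteq R_b$ and $1\le|T|\le2u$;
- $\operatorname{rig}(T)\cup\operatorname{sp}(S')$ avoids $J$ and has size at most $3h-1$.

Here $S'$ is disjoint from $R_J$.

Fix $a\in J\setminus\{b\}$. For each possible value $\Gamma$ of $\operatorname{rig}(T)$, choose a half-set $Y\ni a,b$ avoiding $\Gamma$, and an element $\pi_\Gamma\in L(Y)$ sending $b$ to $a$. Then $T\mapsto T^{\pi_\Gamma}$ is a size-preserving bijection between the subsets of $R_b$ and of $R_a$ with rigid support $\Gamma$. It leaves the conditions on $S'$ unchanged.

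For each such $S'$, Lemma 4 realizes the same map on $T$ using a half-set that also avoids $\operatorname{sp}(S')$. By (7), the resulting group element fixes $S'$. Hence $\hat f(T\cup S')=\hat f(T^{\pi_\Gamma}\cup S')$. The bijection does not depend on $S'$, so the claim follows. Thus $\|g_{b,y}\|_2=\|g_y\|_2/\sqrt j$.

Let $\psi_{b,y}$ be the part of $(f_y)^{R_b}$ of degree at most $2u$. By Hölder's inequality, (F1) and (2),
$$\|\psi_{b,y}\|_2^{4/3}\le H^{2u/3}\|(f_y)^{R_b}\|_{4/3}^{4/3}\le2H^u\mathcal E_{R_b}(f_y).$$
Put $Q_y=j^{-1}\big(\sum_{b\in J}\|\psi_{b,y}\|_2\big)^2$. Orthogonality gives $Q_y\le1$. Hölder's inequality then gives
$$Q_y\le Q_y^{2/3}\le j^{-1/3}\sum_b\|\psi_{b,y}\|_2^{4/3}\le2H^uj^{-1/3}\mathcal E(f_y).$$
Also $\|g\|_2^2=\langle f,g\rangle\le\mathbb E_y\big[\sqrt{Q_y}\,\|g_y\|_2\big]$. By Cauchy–Schwarz,
$$\|g\|_2^2\le2H^uj^{-1/3}\mathcal E_{R_J}(f).$$

Finally choose $J$ uniformly in its domain. Each sparse pair with $b$ in that domain satisfies $\operatorname{sp}(S)\cap J=\{b\}$ with probability at least $j/(2v)$. Each row is chosen with probability $j/v$. Average over $J$ and sum over the domains. ∎

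### Step 5: conclusion

Since the factor is wide, Lemma 5 applies to $\lceil\rho/2\rceil$ arbitrary points of a row. It gives $\kappa(G)\lesssim\rho h$. We are done if $\rho<100\lambda$. Otherwise put $u=\lfloor\rho/(100\lambda)\rfloor\ge1$.

Suppose that, in some outcome satisfying (a), a row $R_b$ contains a set $Z_0$ of $u$ nonexceptional points of $\mathcal S$. Then $\iota(Z_0)\le h+uk^{0.09}\le2h$.

Recall that $G_b$ is transitive on $R_b$ and $|R_b|>\rho$. So a random translate of $Z_0$ adds on average at least $u/2$ new points to any set of size less than $\rho/2$. A union $Z$ of $O(\lambda)$ translates therefore has $|Z|\ge\rho/2$ and $\iota(Z)\lesssim\lambda h$. Lemma 5 gives $\kappa(G)\lesssim\lambda h$, and we are done.

Suppose instead that this never happens, and consider an outcome satisfying (a), (b) and (c). We count the points of $\mathcal S$ by rows.

- In a row containing at least $2u$ of them, at least half are exceptional. Such rows contain at most $2k^{0.97}$ points in total.
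- The other rows indexed by $\operatorname{rig}(\mathcal S)$ contain at most $4uh/(\rho-1)\le k/10$ points.

At least $k/4$ points remain. Also $|\operatorname{sp}(\mathcal S)|\le2h+k\le3h$. Hence $(\mathcal S,b)$ is sparse for at least $k/(8u)$ values of $b$.

These outcomes have probability at least $1/2$. By (3) and Lemma 8,
$$\frac12\cdot\frac{kV}{16d}\cdot\frac k{8u}\le4H^uj^{-1/3}dV.$$
Now $j\gtrsim2^\rho$ and $uH^u\le2^{\lambda u}\le2^{\rho/100}$. It follows that $\rho\lesssim\log(8d/k)$, and so
$$\kappa(G)\lesssim\rho h\lesssim\lambda k\log(8d/k)\lesssim\lambda d\lesssim d/p.$$
This proves (1) and the theorem. ∎

## 8. Two evaluations

We use $\kappa(U)\ge\max\{|U|,\log|U^G|\}$. We also use $\theta(G)\gtrsim\log n$, which follows from part 2 and [FK].

**Hypergraphs.** Let $S_m$ act on $r$-sets, where $2\le r\le m/2$, and put $x=\log(m/r)$. Then $\theta\asymp rx^{r/(r-1)}$.

For the lower bound we may assume $m$ is large and $r<\log\log m$, since otherwise the target is $\asymp\log n$. The action is then primitive, so $\beta=\sqrt n$. A family $U$ of $s\le\log^3m$ edges spans between $rs^{1/r}/e$ and $\sqrt m$ vertices. Hence
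$$\kappa(U)\gtrsim\max\{s,rs^{1/r}\log m\}\ge(r\log m)^{r/(r-1)}.$$
Larger families already have size above the target.

For the upper bound there are two cases.

- If $\binom{2r}r\le2rx$, take a clique on the least $y\ge2r$ vertices with $\binom yr\ge yx$. Then $|U|\asymp yx$ and $y\lesssim rx^{1/(r-1)}$.
- Otherwise take the least $a$ with $\binom{2a}a\ge rx$. Let $U$ consist of the edges formed from $r-a$ fixed vertices and any $a$ out of $2a$ further vertices. Then $|U|\asymp rx$.

In both cases $\log|U^G|\lesssim|U|$, so $\kappa(U)\lesssim|U|$.

**An imprimitive example.** Let $S_{m^2}\times\operatorname{AGL}_m(2)$ act on $[m^2]\times\mathbb F_2^m$, with $m$ large. Then
$$\theta\asymp m\log\log m\asymp\log n\,\log\log\log n.$$

For the upper bound, take the product of a set of size $\asymp m\log\log m/\log m$ with an affine subspace of size $\asymp\log m$.

For the lower bound, note that $\beta\gtrsim m^{3/2}$. Let $|U|\le m^{3/2}$, and let its projection to $\mathbb F_2^m$ have $u$ points. That projection contains at least $1+\log u$ affinely independent points, so $\log|U^G|\gtrsim m\log(2u)$. This suffices if $u\ge\sqrt{\log m}$.

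Otherwise the other projection gives $y:=\log|U^G|/|U|\ge\frac12\sqrt{\log m}$. Then $\kappa(U)=(2^y/y)\log|U^G|\gtrsim m\sqrt{\log m}$.

## References

[AFH] A. Ada, O. Fawzi, H. Hatami, *Spectral norm of symmetric functions*, APPROX–RANDOM 2012.

[B] L. Babai, *Graph isomorphism in quasipolynomial time*, arXiv:1512.03547.

[BK] J. Bourgain, G. Kalai, *Influences of variables and threshold intervals under group symmetries*, GAFA 7 (1997), 438–461.

[DM] J. D. Dixon, B. Mortimer, *Permutation Groups*, Springer, 1996.

[FK] E. Friedgut, G. Kalai, *Every monotone graph property has a sharp threshold*, Proc. AMS 124 (1996), 2993–3002.

[KKLMS] E. Kelman, G. Kindler, N. Lifshitz, D. Minzer, M. Safra, *Towards a proof of the Fourier–Entropy Conjecture?*, GAFA 30 (2020), 1097–1138.

[KL] P. Kleidman, M. Liebeck, *The Subgroup Structure of the Finite Classical Groups*, Cambridge University Press, 1990.

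[KLLM] P. Keevash, N. Lifshitz, E. Long, D. Minzer, *Hypercontractivity for global functions and sharp thresholds*, arXiv:1906.05568.

[M] A. Maróti, *On the orders of primitive groups*, J. Algebra 258 (2002), 631–640.

[O1] OpenAI, *A sharp threshold bound for monotone graph properties*, preprint, September 2026, github.com/openai/math.

[O2] OpenAI, *A uniform influence bound for hypergraph properties*, preprint, October 2026, github.com/openai/math.

[OD] R. O'Donnell, *Analysis of Boolean Functions*, Cambridge University Press, 2014.

[OWZ] R. O'Donnell, J. Wright, Y. Zhou, *The Fourier Entropy–Influence Conjecture for certain classes of Boolean functions*, ICALP 2011.
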